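\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{RK}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Non-unique continuation past a naked singularity]{Non-unique continuation of vacuum spacetimes past a naked point singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Einstein vacuum equations can lose uniqueness at a single singular point. We construct smooth complete initial data in $5+1$ dimensions whose development becomes singular at one point and has a one-parameter family of non-isometric continuations, none of which has a further singular point. The continuations can be made to agree to any prescribed finite order along the Cauchy horizon. A second example shows that no fixed finite degree of differentiability across the horizon restores uniqueness. Both results come from a general theorem which turns a negative mode of a conformally compact Einstein manifold into an exact vacuum spacetime.
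\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}

A Lorentzian metric $G$ is called vacuum if
$$
\Ric[G]=0.
$$
Smooth initial data for this equation have a unique maximal globally hyperbolic development \cite{CG}. Beyond a Cauchy horizon the theorem gives no information, and the Taub--NUT spacetimes, for example, have non-isometric extensions \cite{CI}.

In this paper we study the mildest way in which a Cauchy horizon can appear. Suppose that a vacuum spacetime becomes singular at a single point $O$, and that it is continued into the future of $O$ without further singular points. There is then no timelike singularity and no boundary on which new data could be prescribed. Is the continuation unique? If not, can one continuation be singled out by requiring enough regularity across the future light cone of $O$?

The model of a point singularity is a self-similar spacetime. Let $Z$ be a closed manifold and $M=(0,\infty)\times Z$. Let $O$ be the vertex $\varrho=0$ of this cone, and put $\delta_\lambda(\varrho,x)=(\lambda\varrho,x)$. A metric $G_0$ on $M$ is self-similar if $\delta_\lambda^*G_0=\lambda^2G_0$. The self-similar vacuum metrics of Fefferman--Graham \cite{FG} have, inside each light cone of $O$, the form
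\begin{equation}\label{cone}
G_0=-d\tau^2+\tau^2g^+ .
\end{equation}
Here $(X^{n+1},g^+)$ is conformally compact Einstein (CCE). This means that $\Ric[g^+]=-ng^+$, that $X$ is the interior of a compact manifold with boundary, and that $x^2g^+$ extends to a $C^2$ metric on $\overline X$ for a boundary defining function $x$. These spacetimes and their extensions across the light cone have been studied by Anderson \cite{A1,A2}, Rodnianski--Shlapentokh-Rothman \cite{RS1} and Cicortas \cite{Ci}.

There is some evidence in favor of a selection principle. A conformal infinity may have several CCE fillings \cite{HP}, and each of them gives an interior \eqref{cone}. But by Biquard's unique continuation theorem \cite{Bi}, two fillings which agree to order higher than $x^n$ are isometric near infinity. So among the metrics \eqref{cone}, a fixed number of derivatives along the light cone determines the interior near it. For the Einstein--scalar field system, Mart\'in-Garc\'ia and Gundlach \cite{MG} found numerically that exactly one discretely self-similar continuation of Choptuik's solution has a regular center, while all the others have a timelike singularity. The constructions of naked singularities by Christodoulou \cite{Ch} for a scalar field, and by An--Zhang \cite{AZ} and Rodnianski--Shlapentokh-Rothman \cite{RS2,S} in vacuum, concern the formation of the singularity.

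For parabolic equations more is known. Non-unique evolution after an isolated singularity was found by Angenent, Ilmanen and Vel\'azquez for mean curvature flow (see \cite{Il}), by Angenent--Knopf \cite{AK} for Ricci flow, and recently by Dahne--\v Sver\'ak \cite{DS} for the complex Ginzburg--Landau equation. Jia and \v Sver\'ak \cite{JS} proposed the instability of a self-similar solution as a source of non-uniqueness for the Navier--Stokes equations. Albritton, Bru\'e and Colombo \cite{ABC} carried this out with an external force.

We show that the same mechanism operates in vacuum general relativity, and that it defeats every selection principle based on a fixed finite number of derivatives.

\subsection{Statement of results}

A temporal function is a smooth function with timelike gradient, increasing toward the future. A metric of class $W^{2,p}_{loc}$ for all $p<\infty$ is of class $C^{1,\alpha}$ for all $\alpha<1$, and its curvature lies in $L^p_{loc}$. We call it vacuum if its Ricci tensor vanishes almost everywhere. We call two metrics \emph{isometric near $O$} if some homeomorphism between neighborhoods of $O$ in $M\cup\{O\}$ fixes $O$ and is, away from the light cones of $O$, a smooth isometry preserving the time orientation.

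\begin{theo}\label{main1}
Let $k\ge2$ be an integer. There exist a self-similar vacuum metric $G_0$ on a $6$-dimensional cone $M=(0,\infty)\times Z$, a temporal function $\cT$ with $\cT\circ\delta_\lambda=\lambda\cT$, a number $T>0$, and vacuum metrics $G_c$, $0<c\le1$, on $M_T=\{\cT<T\}$, with the following properties.
\begin{enumerate}
\item The hypersurface $\Sigma=\{\cT=-1\}$ is diffeomorphic to $\R^3\times\Sp^2$ and is complete. The curvature of $G_0$ blows up along a timelike geodesic from $\Sigma$ to $O$. Let $I$ be the chronological future of $O$ and $\cH=\partial I$. The future domain of dependence of $\Sigma$ is $\{\cT\ge-1\}\setminus\overline I$, and $G_c=G_0$ outside $I$.
\item For each $c\in[0,1]$, the function $\cT$ is temporal for $G_c$. Every past-inextendible causal curve starting in $\{\cT>-1\}$ either meets $\Sigma$ or converges to $O$.
\item $G_c-G_0$ is of class $C^k$ on $M_T$, and $\lambda^{-2}\delta_\lambda^*G_c-G_0\to0$ in $C^k_{loc}$ as $\lambda\to0$.
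\item No two of the metrics $G_c$, $c\in[0,1]$, are isometric near $O$.
\item Each $G_c$ is smooth away from $\cH$, and of class $W^{2,p}_{loc}$ for all $p<\infty$ across $\cH$. In particular the initial data on $\Sigma$ are smooth.
\end{enumerate}
\end{theo}

In Theorem \ref{main1} the continuations agree with each other to order $k$ along the Cauchy horizon $\cH$, but we claim only limited regularity there for each of them. A loss of regularity at the horizon is expected for singularities that form from smooth data; see the conjecture in \cite{GHM}. Our second result shows that this loss is not the cause of the non-uniqueness.

\begin{theo}\label{main2}
Let $k\ge2$ be an integer. There exist $M,G_0,\cT,T,G_c$ in dimension $6$ which satisfy {\rm(1)--(4)} of Theorem \ref{main1}, and also
\begin{enumerate}
\item[$(5')$] $G_0$ is real analytic near $\cH$. Each $G_c$ is of class $C^k$ across $\cH$, is of class $W^{2,p}_{loc}$ for all $p<\infty$ across the past light cone of $O$, and is smooth elsewhere.
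\end{enumerate}
\end{theo}

The initial metric in Theorem \ref{main2} is of class $C^{1,\alpha}$ along one hypersurface, which is the type of regularity that occurs in \cite{RS2,S}.

Both theorems follow from a criterion which holds in all spacetime dimensions at least five and needs no symmetry. On a CCE manifold consider the Einstein operator
$$
L=\nabla^*\nabla-2\mathring R,\qquad (\mathring Rh)_{ij}=R_{ikjl}h^{kl},\qquad \mathring Rg^+=\Ric[g^+],
$$
acting on square integrable symmetric $2$-tensors. The $O$-notation below is explained in Section \ref{S:prelim}.

\begin{theo}\label{main3}
Let $(X^{n+1},g^+)$ be a CCE manifold with $n\ge3$, and suppose that $-\mu=\inf\operatorname{spec}L$ is negative. Let $a>0$ be given by $a(a+n)=\mu$. Then there are a nonzero tensor $\varphi$ with $L\varphi=-\mu\varphi$, and a smooth vacuum metric on $(0,\tau_0)\times X$, for some $\tau_0>0$, of the form
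\begin{equation}\label{form}
G=-d\tau^2+\tau^2\gamma_\tau+\tau^2u,\qquad \gamma_\tau=g^++\tau^a\varphi+O(\tau^{2a}),\qquad u=O(\tau^\infty).
\end{equation}
\end{theo}

The function $\tau$ vanishes on the whole light cone, and not only at $O$. Therefore $G$ agrees with \eqref{cone} along the light cone to an order which increases with $a$. What remains is to find a singularity whose future interior is very unstable. For this we use B\"ohm's Einstein metrics on $\R^3\times\Sp^2$ \cite{B1,B2}.

\begin{RK}
The scope of the results is limited as follows.
\begin{enumerate}
\item Our data are asymptotically conical rather than asymptotically flat, and they have a large symmetry group. We make no claim about generic data.
\item The examples depend on $k$. We do not decide whether $C^\infty$ regularity across $\cH$ selects a continuation.
\item The construction does not apply in $3+1$ dimensions, where \eqref{cone} is flat.
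\end{enumerate}
\end{RK}

Here is the plan of the paper. Section \ref{S:prelim} collects the standard facts we use. In Section \ref{S:unstable} we prove Theorem \ref{main3} and find an invariant which measures the size of the unstable mode. Section \ref{S:fill} treats the fillings of $\Sp^2\times\Sp^2$, and Section \ref{S:ss} assembles them into the spacetime $G_0$. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{S:proof}. A change of variables is carried out in Appendix \ref{App}.

\section{Preliminaries}\label{S:prelim}

Let $(X^{n+1},g^+)$ be a CCE manifold with $n\ge3$. Its sectional curvature tends to $-1$ at infinity and its injectivity radius is positive; see \cite{Lee}. Since it is Einstein, all derivatives of its curvature are bounded. Hence the Sobolev, product and elliptic estimates hold in the spaces $H^m(X)$. We write $H^\infty=\bigcap_mH^m(X)$.

We put $s=\log\tau$ and measure tensors on $\R\times X$ with the metric $ds^2+g^+$. We write $u=O(\tau^b)$ if $\|\partial_s^ju(s)\|_{H^m}\le C_{j,m}\tau^b$ for all $j,m$ and all small $\tau$. We write $u=O(\tau^\infty)$ if this holds for every $b$.

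\subsection{The Einstein operator}

A symmetric $2$-tensor is TT if its trace and divergence vanish. On TT tensors, the linearization of $g\mapsto\Ric[g]+ng$ at $g^+$ is $\frac12L$. Moreover $L-2n$ is the Lichnerowicz Laplacian, so that
\begin{equation}\label{comm}
\tr Lh=(\nabla^*\nabla+2n)\tr h,\qquad \dv Lh=(\nabla^*\nabla+n)\dv h
\end{equation}
for all $h$; see \cite{Be,Lee}.

\begin{lemm}\label{L:eigen}
If $-\mu=\inf\operatorname{spec}L<0$, then $L\varphi=-\mu\varphi$ for some nonzero TT tensor $\varphi\in H^\infty$.
\end{lemm}

\begin{proof}
The function $t=-\log x$ satisfies $|dt|\to1$ and $\Delta t\to n$ at infinity. Fix a small $\epsilon>0$. From $\int f^2\Delta t=-2\int f\langle df,dt\rangle$ we get $\|df\|^2\ge(\frac{n^2}4-\epsilon)\|f\|^2$ for functions supported outside a large compact set. There we also have $\langle\mathring Rh,h\rangle\le(1+\epsilon)|h|^2$. Since $n^2/4>2$, Kato's inequality shows that $L\ge0$ on tensors supported outside a compact set. The negative spectrum is therefore discrete, and $-\mu$ has an eigentensor $\varphi\in H^\infty$. By \eqref{comm}, its trace and divergence lie in the kernels of positive operators, so they vanish.
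\end{proof}

\subsection{The Gaussian gauge}

Let $G=-d\tau^2+\tau^2\gamma$, where $\gamma$ is a family of metrics on $X$, and put $P=\frac12\gamma^{-1}\partial_s\gamma$. The shape operator of the slices is $\tau^{-1}(1+P)$. The Riccati equation gives
\begin{equation}\label{tidal}
\Rm(\cdot,\partial_\tau)\partial_\tau=-\tau^{-2}(\partial_sP+P+P^2).
\end{equation}
Together with the Gauss--Codazzi equations, this gives
\begin{equation}\label{gauss}
\begin{aligned}
\Ric[G](\partial_s,\partial_s)&=-\tr(\partial_sP+P+P^2),\\
\Ric[G](\partial_s,\cdot)|_{TX}&=\dv_\gamma P-d\tr P,\\
\Ric[G]|_{TX}&=\Ric[\gamma]+n\gamma+\gamma\big(\partial_sP+nP+(\tr P)(1+P)\big).
\end{aligned}
\end{equation}
We denote this triple by $\cR(\gamma)$. Its linearization at $g^+$ in the direction $\tau^\lambda h$ is $\tau^\lambda\cR_\lambda h$, where the first two components of $\cR_\lambda h$ are
\begin{equation}\label{lin1}
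-\tfrac12\lambda(\lambda+1)\tr h,\qquad \tfrac12\lambda(\dv h-d\tr h).
\end{equation}
If $h$ is TT, then
\begin{equation}\label{lin2}
\cR_\lambda h=\big(0,\,0,\,\tfrac12(L+\lambda(\lambda+n))h\big).
\end{equation}

\subsection{Energy estimates}

Let $D$ be the connection of $ds^2+g^+$, and let $\gamma=g^++O(\tau^a)$ with $a>0$. For $s\le s_0$ consider a system
\begin{equation}\label{wave}
(-ds^2+\gamma+u)^{\alpha\beta}D_\alpha D_\beta u=B(s,x,u,Du)+f
\end{equation}
for a symmetric $2$-tensor $u$. Here $f=O(1)$, $B(s,x,0,0)=0$, and all derivatives of $B$ are bounded uniformly in $(s,x)$ when $u$ and $Du$ are small. Put $\|u\|_m=\|u\|_{H^{m+1}}+\|\partial_su\|_{H^m}$.

\begin{lemm}\label{L:energy}
If $s_0$ is sufficiently negative, there are constants $\delta>0$ and $C_m$, $m\ge n+2$, with the following property. For any $s_1<s_0$, the solution of \eqref{wave} with zero Cauchy data at $s_1$ exists in $H^\infty$ as long as $s\le s_0$ and $\|u\|_{n+2}\le\delta$. On that interval
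$$
\|u(s)\|_m\le C_m\int_{s_1}^se^{C_m(s-s')}\|f(s')\|_{H^m}\,ds'.
$$
\end{lemm}

This is the local existence theorem for quasilinear wave equations, with its continuation criterion and energy inequality \cite[Chapter VI]{Ho}, applied in a uniformly locally finite atlas of $X$. The constants do not depend on $s_1$ because the bounds on the coefficients are uniform in $s$.

\section{Unstable solutions inside the light cone}\label{S:unstable}

We first solve the Einstein equation to infinite order at $\tau=0$. The error then decays faster than any growth allowed by Lemma \ref{L:energy}, and it can be removed. This use of a high order approximation follows Grenier \cite{Gr}. Throughout the section, $\mu$ and $a$ are as in Theorem \ref{main3}, and $\varphi$ is given by Lemma \ref{L:eigen}.

\subsection{The formal solution}

Let $S=(S_0,S_1,S_2)$ consist of a function, a $1$-form and a symmetric $2$-tensor on $X$. We call $S$ \emph{$\lambda$-compatible} if the tensor
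$$
\widetilde S=\tau^\lambda(S_0\,ds^2+2S_1\,ds+S_2)
$$
satisfies $\dv\widetilde S=\frac12d\tr\widetilde S$ with respect to \eqref{cone}. Since \eqref{cone} is Ricci-flat, the linearized Bianchi identity says that $\cR_\lambda h$ is $\lambda$-compatible for every $h$.

\begin{lemm}\label{L:linear}
If $\lambda>a$ and $S\in H^\infty$ is $\lambda$-compatible, then $\cR_\lambda h=S$ for some $h\in H^\infty$.
\end{lemm}

\begin{proof}
For a $1$-form $\xi$ put $(K\xi)_{ij}=\nabla_i\xi_j+\nabla_j\xi_i-\frac2{n+1}(\dv\xi)g^+_{ij}$. Then
$$
-\int\langle\dv K\xi,\xi\rangle=\int|\nabla\xi|^2+\frac{n-1}{n+1}(\dv\xi)^2+n|\xi|^2 ,
$$
so the elliptic operator $\dv K$ is invertible on $H^\infty$. Hence the trace and the divergence of a tensor $h'=fg^++K\xi$ can be prescribed freely in $H^\infty$. By \eqref{lin1} we can arrange that the first two components of $\cR_\lambda h'$ are $S_0$ and $S_1$. After subtracting $\cR_\lambda h'$, we may assume $S_0=0$ and $S_1=0$.

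Now $\tr\widetilde S=\tau^{\lambda-2}\tr S_2$ and $(\dv\widetilde S)(\partial_\tau)=-\tau^{\lambda-3}\tr S_2$. So the $\partial_\tau$ component of the compatibility condition is $\lambda\tr S_2=0$. Its tangential component is $\dv S_2=\frac12d\tr S_2$. Thus $S_2$ is TT.

Since $\lambda(\lambda+n)>\mu$, we may define $h=2(L+\lambda(\lambda+n))^{-1}S_2\in H^\infty$. This tensor is TT by \eqref{comm}, and $\cR_\lambda h=S$ by \eqref{lin2}.
\end{proof}

\begin{lemm}\label{L:formal}
There is a family $\gamma=g^++\tau^a\varphi+O(\tau^{2a})$ with $\cR(\gamma)=O(\tau^\infty)$.
\end{lemm}

\begin{proof}
Put $\theta=\tau^a$, so that $\partial_s=a\theta\partial_\theta$. If $\gamma-g^+$ is a smooth $H^\infty$-valued function of $\theta$ which vanishes at $\theta=0$, then by \eqref{gauss} so is $\cR(\gamma)$. We construct $h_j\in H^\infty$ such that $\gamma_j=g^++\sum_{i=1}^j\theta^ih_i$ satisfies $\cR(\gamma_j)=O(\theta^{j+1})$.

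By \eqref{lin2} we can take $h_1=\varphi$. Suppose that $j\ge2$ and $\cR(\gamma_{j-1})=\theta^jS+O(\theta^{j+1})$. The coefficient of $\theta^j$ in the contracted Bianchi identity of $-d\tau^2+\tau^2\gamma_{j-1}$ shows that $S$ is $ja$-compatible. Lemma \ref{L:linear} gives $h_j$ with $\cR_{ja}h_j=-S$, which completes the induction.

Finally, Borel's lemma in the Fr\'echet space $H^\infty$ gives a smooth function $\gamma$ of $\theta$ with Taylor series $g^++\sum\theta^jh_j$.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $G_*=-d\tau^2+\tau^2\gamma$ with $\gamma$ as in Lemma \ref{L:formal}. We look for $G=G_*+\tau^2u$ in wave gauge relative to $G_*$. That is, we solve
\begin{equation}\label{reduced}
\Ric[G]-\tfrac12\mathcal L_WG=0,\qquad W^\nu=G^{\alpha\beta}\big(\Gamma[G]-\Gamma[G_*]\big)^\nu_{\alpha\beta}.
\end{equation}
The left side does not change when $G$ and $G_*$ are multiplied by the same constant. So the factor $\tau^2=e^{2s}$ enters only through its logarithmic derivative, and \eqref{reduced} is a system of the form \eqref{wave} with $f=2\Ric[G_*]=O(\tau^\infty)$.

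Let $u_j$ be the solution with zero Cauchy data at $s=-j$. As long as $\|u_j\|_{n+2}\le\delta$, Lemma \ref{L:energy} gives
\begin{equation}\label{decay}
\|u_j(s)\|_m\le C_{m,N}\,e^{Ns}\qquad\text{for all } m\ge n+2\text{ and }N>C_m,
\end{equation}
with constants independent of $j$. After decreasing $s_0$, the case $m=n+2$ gives $\|u_j\|_{n+2}\le\delta/2$. Hence $u_j$ exists on $[-j,s_0]$ and satisfies \eqref{decay} there. The equation bounds the higher $s$-derivatives in the same way. A subsequence converges smoothly on compact sets to a solution $u=O(\tau^\infty)$ of \eqref{reduced}.

It remains to check the gauge condition. The Bianchi identity gives $\Box_GW+\Ric[G](W)=0$. After multiplication by $\tau^2$, this is a linear wave system with bounded coefficients on $(-\infty,s_0]\times X$. So $\|W(s)\|_0\le Ce^{C(s-s')}\|W(s')\|_0$ for $s'<s$. Since $W=O(\tau^\infty)$, letting $s'\to-\infty$ gives $W=0$. Thus $\Ric[G]=0$.
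\end{proof}

\subsection{An invariant of the solution}

Let $G$ be a metric of the form \eqref{form} with $\varphi$ replaced by $c\varphi$, $c\ge0$. We show how to recover $c$ from the geometry.

For $p\in(0,\tau_0)\times X$, let $d(p)$ be the supremum of the lengths of the future-directed timelike curves in $(0,\tau_0)\times X$ which end at $p$. We call a future-directed unit speed timelike geodesic $\beta:(0,\ell_0)\to(0,\tau_0)\times X$ \emph{radial} if $d(\beta(\ell))/\ell\to1$ as $\ell\to0$. The endomorphism $\Rm(\cdot,\dot\beta)\dot\beta$ acts on the Euclidean space $\dot\beta^\perp$, so it has a well defined norm.

\begin{lemm}\label{L:inv}
The projection to $X$ of a radial geodesic converges as $\ell\to0$, and
$$
\sup_{\beta\ \mathrm{radial}}\ \lim_{\ell\to0}\ \ell^{2-a}\,\big|\Rm(\cdot,\dot\beta)\dot\beta\big|=\tfrac12a(a+1)\,c\,\sup_X|\varphi| .
$$
\end{lemm}

\begin{proof}
In this proof $N$ is an arbitrarily large number and all estimates are pointwise. Both $G(\nabla\tau,\nabla\tau)$ and $G(\partial_\tau,\partial_\tau)$ equal $-1+O(\tau^N)$. Hence $d/\tau\to1$ uniformly as $\tau\to0$.

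Write the velocity of a unit speed timelike geodesic as $\dot\tau\partial_\tau+V$ with $V\in TX$, and put $|V|^2=\tau^2\gamma(V,V)$. The normalization and the geodesic equation give
$$
|V|^2=\dot\tau^2-1+O(\tau^N)\dot\tau^2,\qquad \ddot\tau=-\tau^{-1}\big(1+O(\tau^a)\big)|V|^2+O(\tau^N)\dot\tau^2 .
$$
Hence $Q=\tau^2(\dot\tau^2-1)$ satisfies
\begin{equation}\label{Q}
|dQ/d\tau|\le C\tau^{a-1}|Q|+C_N\tau^N .
\end{equation}

Along a radial geodesic $\tau\to0$, so $Q$ has a limit $Q_0\ge0$. If $Q_0>0$, then $\dot\tau\to\infty$, which contradicts $\tau/\ell\to1$. So $Q_0=0$, and Gronwall's inequality shows that $Q$ and $|V|$ are $O(\tau^N)$. In particular the projection converges to a point $x\in X$. Now \eqref{tidal}, with $P=\frac12ac\,\tau^a\varphi+O(\tau^{2a})$, shows that the limit in the statement equals $\frac12a(a+1)c\,|\varphi(x)|$.

Every $x\in X$ occurs in this way. Indeed, take the geodesics which start at $(1/j,x)$ with $V=0$. By \eqref{Q} they satisfy $|Q|+|V|\le C_N\tau^N$ uniformly in $j$. So a subsequence converges to a radial geodesic whose projection tends to $x$.
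\end{proof}

\section{Unstable fillings of $\Sp^2\times\Sp^2$}\label{S:fill}

The metrics in this section, and their spiraling around a cone, are due to B\"ohm \cite{B1,B2}. For their conformal infinities see also \cite{AUW}, and for the instability of B\"ohm metrics see \cite{GHP}. We prove the statements that we need.

\subsection{The fillings}

Let $g_1,g_2$ be the unit round metrics on the two factors of $Y=\Sp^2\times\Sp^2$. For $z\in\R$ put
$$
h_z=\tfrac13\big(e^{2z}g_1+e^{-2z}g_2\big).
$$
A metric $dt^2+R(t)^2h_{z(t)}=dt^2+A^2g_1+B^2g_2$ has Einstein constant $-4\kappa$ if and only if
\begin{equation}\label{int}
z''+4\frac{R'}Rz'=-\frac{3\sinh2z}{R^2},\qquad R''=R(\kappa-z'^2),\qquad R'^2=\kappa R^2+E,
\end{equation}
where $E=\cosh2z+\frac13R^2z'^2$. The quantity $E\ge1$ is invariant under scaling of the metric, and
$$
E'=-2RR'z'^2 .
$$

For $\varepsilon\ge0$ let $\hat g_\varepsilon$ be the solution with $\kappa=\varepsilon^2$ and
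$$
A(0)=0,\quad A'(0)=1,\quad B(0)=1,\quad B'(0)=0.
$$
This singular initial value problem has a unique local solution. It defines a smooth metric near $\{0\}\times\Sp^2$ in $X=\R^3\times\Sp^2$, and it depends continuously on $\varepsilon$; see \cite[Section 2]{B1} and \cite{EW}.

Since $R'>0$ initially, we have $R'\ge1$ for all $t>0$, and $E$ is nonincreasing. This bounds $z$ and $Rz'$ away from $t=0$. So the solution exists for all $t$, and $R\to\infty$. Note that $z\to-\infty$ as $t\to0$, locally uniformly in $\varepsilon$. In particular $z\not\equiv0$, so all zeros of $z$ are simple.

For $\varepsilon>0$ we put $g^+_\varepsilon=\varepsilon^2\hat g_\varepsilon$, which solves \eqref{int} with $\kappa=1$.

\begin{lemm}\label{L:bohm}
As $\varepsilon\to0$, the metrics $g_\varepsilon^+$ have the following properties.
\begin{enumerate}
\item $\sup_{R\ge1}E\to1$.
\item The number of zeros of $z$ tends to infinity.
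\item $\inf\operatorname{spec}L\to-\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider first $\hat g_0$. With $v=Rz'$ and $d\vartheta=dt/R$, the system \eqref{int} becomes
$$
\frac{dz}{d\vartheta}=v,\qquad \frac{dv}{d\vartheta}=-3\sqrt E\,v-3\sinh2z,\qquad E=\cosh2z+\tfrac13v^2 .
$$
Since $R$ grows at most linearly, $\vartheta\to\infty$. The function $E$ is proper and $dE/d\vartheta=-2\sqrt E\,v^2$. So $(z,v)\to(0,0)$ by LaSalle's principle. The linearization at the origin has characteristic polynomial $\lambda^2+3\lambda+6$, whose roots are not real. Hence $z$ has infinitely many zeros. Assertions (1) and (2) now follow from continuous dependence on $\varepsilon$ and the monotonicity of $E$.

We also get $R'\to1$ for $\hat g_0$. So the metrics $\lambda^{-2}\hat g_0$ converge smoothly on compact annuli, as $\lambda\to\infty$, to the cone $dt^2+t^2h_0$. On this cone the planes tangent to one sphere have curvature $2/t^2$, and the planes spanned by one vector from each sphere have curvature $-1/t^2$. The tensor $b=\frac13t^2(g_1-g_2)$ therefore satisfies
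$$
|b|^2=4,\qquad|\nabla b|^2=8/t^2,\qquad\langle\mathring Rb,b\rangle=16/t^2 .
$$
For $\psi=t^{-3/2}\chi(\log t)$ with $\chi\in C_c^\infty(\R)$ we obtain
$$
\frac{\langle L(\psi b),\psi b\rangle_{L^2}}{4\operatorname{vol}(Y,h_0)}=\int_0^\infty\Big(\psi'^2-\frac{6\psi^2}{t^2}\Big)t^4\,dt=\int_\R\Big(\chi'^2-\frac{15}4\chi^2\Big).
$$
This is negative for a suitable $\chi$. Hence some compactly supported tensor has negative Rayleigh quotient for $\hat g_0$. For some $c_0>0$ and all small $\varepsilon$, its Rayleigh quotient for $\hat g_\varepsilon$ is at most $-c_0$. By scaling, $\inf\operatorname{spec}L\le-c_0\varepsilon^{-2}$ for $g_\varepsilon^+$.
\end{proof}

\subsection{Regularity at the light cone}

From now on $\kappa=1$. Outside the light cones we will use the metrics
\begin{equation}\label{extmetric}
d\sigma^2+\sigma^2\big(-dt^2+R(t)^2h_{z(t)}\big),\qquad\sigma>0 .
\end{equation}
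Such a metric is vacuum if and only if
\begin{equation}\label{ext}
z''+4\frac{R'}Rz'=\frac{3\sinh2z}{R^2},\qquad R''=R(1-z'^2),\qquad R'^2=R^2-E,
\end{equation}
where now $E=\cosh2z-\frac13R^2z'^2$. The third equation is preserved by the first two.

In the interior \eqref{cone} we put $r=\tau R$ and $w=R^{-2}$. In the exterior \eqref{extmetric}, where $R'\neq0$, we put $r=\sigma R$ and $w=-R^{-2}$. By Appendix \ref{App}, in both cases the spacetime metric is
\begin{equation}\label{rw}
-w\,dr^2-r\,dr\,dw-\frac{r^2E}{4F}\,dw^2+r^2h_z ,
\end{equation}
where $F=(R'/R)^2$ and
\begin{equation}\label{EF}
F=1+wE=\frac{1+w\cosh2z}{1-\frac43w^2z_w^2},\qquad E=\cosh2z+\tfrac43wFz_w^2 .
\end{equation}
The function $z(w)$ satisfies
\begin{equation}\label{ode}
wz_{ww}-z_w=w^2\Big(\frac{z_w}w\Big)_w=\Phi,\qquad \Phi=-\frac{3\sinh2z+2wz_w(E+4wFz_w^2)}{4F}.
\end{equation}
The $(r,w)$ block of \eqref{rw} has determinant $-r^2/(4F)$. So the metric remains Lorentzian at $w=0$, which is a null hypersurface.

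We call a solution of \eqref{ode} on one side of $w=0$ \emph{tame} if $z$, $wz_w^2$, $F$ and $1/F$ are bounded. A tame solution has a limit $z(0)$, and it satisfies
\begin{equation}\label{Phi}
|\Phi|\le C\big(|z|+|wz_w|\big).
\end{equation}
The solution given by $g_\varepsilon^+$ is tame on $(0,1]$, because $E$ is bounded there. We denote its limit by $y(\varepsilon)$. The estimate $|z-y(\varepsilon)|\le C\sqrt w$ holds locally uniformly in $\varepsilon$, so $y$ is continuous.

\begin{lemm}\label{L:match}
A tame solution with $z(0)=y$ satisfies
$$
z_w=\tfrac34\sinh2y+O(w\log|w|),\qquad z_{ww}=O(\log|w|).
$$
Two tame solutions on opposite sides of $w=0$ with the same limit define a vacuum metric \eqref{rw} of class $W^{2,p}_{loc}$ for all $p<\infty$.
\end{lemm}

\begin{proof}
Since $\Phi$ is bounded, integrating \eqref{ode} shows that $z_w$ is bounded. Then $\Phi=-\frac34\sinh2y+O(w)$. Integrating \eqref{ode} again gives the first estimate, and $wz_{ww}=z_w+\Phi$ gives the second.

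So the joined function $z$ is of class $W^{2,p}$. By \eqref{EF}, $\Phi$ is a smooth function of $(w,z,z_w)$ near $w=0$. Hence $(wz_w^2)_w=z_w^2+2z_w(z_w+\Phi)$ is of class $W^{1,p}$. The coefficients of \eqref{rw} are smooth functions of $r$, $w$, $z$ and $wz_w^2$, which proves the last assertion.
\end{proof}

With $x=\sqrt w$ we have $x^2g^+_\varepsilon=F^{-1}dx^2+h_z$. So the lemma also shows that $g_\varepsilon^+$ is CCE, with conformal infinity $[h_{y(\varepsilon)}]$. When $y(\varepsilon)=0$ the regularity is much better.

\begin{lemm}\label{L:analytic}
There is $w_0\in(0,1)$ with the following property. If $\varepsilon$ is small and $y(\varepsilon)=0$, then $z$ extends to a real analytic solution of \eqref{ode} on $[-w_0,w_0]$, which vanishes only at $w=0$. Its $C^1$ norm tends to zero as $\varepsilon\to0$ through such values.
\end{lemm}

\begin{proof}
Let $\sup_{R\ge1}E=1+m^2$, so that $m\to0$ with $\varepsilon$. On $(0,1]$ we have $|z_w|\le mw^{-1/2}$ by \eqref{EF}. Suppose that $|z_w|\le Cmw^\nu$ for some $\nu>-1$. Since $z(0)=0$, \eqref{ode} and \eqref{Phi} give
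$$
\Big|\frac{z_w}w\Big|\le Cm\Big(1+\int_w^1\omega^{\nu-1}\,d\omega\Big).
$$
We apply this with $\nu=-\frac12$ and then with $\nu=\frac12$, and find $|z_w|\le Cmw$. Thus $\zeta=z/w^2$ and $\eta=w\zeta_w$ are bounded by $Cm$.

In these variables $\Phi=w^2\Psi(w,\zeta,\eta)$. The function $\Psi$ is holomorphic for $|\zeta|,|\eta|<2$ and $|w|$ small, and $\Psi(w,0,0)=0$. Equation \eqref{ode} becomes $(w^2\eta)_w=w^2\Psi$. Since $\eta$ is bounded, it follows that $\zeta$ has a limit $\zeta_0$ and that
\begin{equation}\label{fix}
\eta(w)=wJ(w),\qquad\zeta(w)=\zeta_0+\int_0^wJ,\qquad J(w)=\int_0^1\omega^2\,\Psi(\cdot,\zeta,\eta)(\omega w)\,d\omega .
\end{equation}

For a small fixed $w_0$ and $|\zeta_0|\le\frac12$, the right side of \eqref{fix} is a contraction of the set $\sup(|\zeta|+|\eta|)\le1$. This is true both for continuous functions on $(0,w_0]$ and for holomorphic functions on $\{|w|<2w_0\}$. By uniqueness, $(\zeta,\eta)$ is the restriction of the holomorphic fixed point. Since $\Psi(w,0,0)=0$, this fixed point satisfies $|\zeta-\zeta_0|+|\eta|\le\frac12|\zeta_0|$ if $w_0$ is small. Finally, $\zeta_0\ne0$ because $z\not\equiv0$, and $|\zeta_0|\le Cm$.
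\end{proof}

\subsection{The conformal infinities}

The next lemma uses a count of zeros, as in the shooting construction of self-similar wave maps \cite{Biz}.

\begin{lemm}\label{L:shoot}
On every interval $(0,\varepsilon_*)$, the function $y$ takes the value zero and also a nonzero value.
\end{lemm}

\begin{proof}
We may assume that $\varepsilon_*$ is small. The zeros of $z$ are simple, and they stay away from $t=0$ locally uniformly in $\varepsilon$. If $y$ had no zero on $(0,\varepsilon_*)$, they would also stay away from $w=0$ locally uniformly in $\varepsilon$. If $y$ vanished identically, the same would hold by Lemma \ref{L:analytic}. In both cases the number of zeros would be finite and locally constant, and hence constant. This contradicts Lemma \ref{L:bohm}(2).
\end{proof}

\section{A self-similar spacetime with one singular point}\label{S:ss}

\subsection{The exterior region}

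Let $\varepsilon$ be small with $y(\varepsilon)=0$. By Lemma \ref{L:analytic} the metric \eqref{rw} is real analytic for $|w|\le w_0$, so it is vacuum for $w<0$ as well. There we put $R=(-w)^{-1/2}$ and $dt=-dR/(R\sqrt F)$. This gives a solution of \eqref{ext} on $(-\infty,t_*]$, where we normalize $t$ by $t_*<0$ and $\cosh t_*=w_0^{-1/2}$.

\begin{lemm}\label{L:ext}
If $\varepsilon$ is small enough, this solution exists for all $t\in\R$. As $t\to+\infty$ we have $R\to\infty$, and $z$ is a tame solution of \eqref{ode}. As $\varepsilon\to0$, we have $\sup_\R|z|\to0$, and $R\to\cosh t$ in $C^1_{loc}$.
\end{lemm}

\begin{proof}
By Lemma \ref{L:analytic}, the data at $t_*$ converge to those of the solution $R=\cosh t$, $z=0$. Fix a large $t_1$. By continuous dependence, the solution exists up to $t_1$ when $\varepsilon$ is small. At $t_1$ we have $R'>0$, the number $R_1=R(t_1)$ is large, and $|z|+R|z'|\le\epsilon_1$, where $\epsilon_1\to0$ with $\varepsilon$.

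Consider an interval $[t_1,t_2]$ on which $m=\sup|z|\le1$. There the last equation of \eqref{ext} gives $R'\ge R/2$. Integrating $(R^4z')'=3R^2\sinh2z$, we obtain
$$
|z'|\le\epsilon_1R_1^3R^{-4}+CmR^{-2},
$$
with an absolute constant $C$. Integrating once more gives $m\le2\epsilon_1+CmR_1^{-2}$. If $t_1$ was chosen large enough, then $m\le3\epsilon_1<1$. So these bounds hold for all $t\ge t_1$. The solution is global, $Rz'$ is bounded, and $F\to1$. This proves the lemma.
\end{proof}

\subsection{Construction of $G_0$}

Fix $k\ge2$. By Lemma \ref{L:bohm} we can choose $\varepsilon_*$ so that, for all $\varepsilon<\varepsilon_*$, the metric $g_\varepsilon^+$ has $E\le\frac32$ on $\{R\ge1\}$ and its exponent in Theorem \ref{main3} satisfies
\begin{equation}\label{large}
a>2k+2 .
\end{equation}
Exchanging the two spheres replaces $z$ by $-z$. So by Lemma \ref{L:shoot} and the intermediate value theorem, there is a neighborhood $U$ of $0$ such that every $y\in U$ is the limit of $z$ for one of these fillings, possibly after the exchange.

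By Lemmas \ref{L:shoot} and \ref{L:ext}, we can choose a small $\varepsilon_-<\varepsilon_*$ with $y(\varepsilon_-)=0$ whose exterior solution has $z(+\infty)\in U$. Let $X_-=(X,g^+_{\varepsilon_-})$. Let $X_+$ be a filling with parameter less than $\varepsilon_*$ and with limit $z(+\infty)$.

Using the coordinates $(r,w)$, we attach the cone \eqref{cone} over $X_-$ to the end $t=-\infty$ of the exterior, and the cone over $X_+$ to the end $t=+\infty$. The dilations of $\tau$, $\sigma$ and $r$ fit together, and their orbit space $Z$ is a closed $5$-manifold. We obtain a self-similar vacuum metric $G_0$ on $M=(0,\infty)\times Z$.

Let $I_\pm$ be the two interiors and $\cH_\pm=\partial I_\pm$. The metric $G_0$ is real analytic near $\cH_-$ by Lemma \ref{L:analytic}. It is of class $W^{2,p}_{loc}$ near $\cH_+$ by Lemma \ref{L:match}, and it is smooth elsewhere.

\begin{lemm}\label{L:time}
If $\varepsilon_-$ is small enough, there is a smooth function $\cT$ on $M$ with timelike gradient and $\cT\circ\delta_\lambda=\lambda\cT$. It is positive on $\overline{I_+}$ and negative on $\overline{I_-}$. In the exterior it has the sign of $t$, and $\partial_t\cT>0$.
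\end{lemm}

\begin{proof}
Near $\cH_\pm$ we take $\cT=\pm r\sqrt{1+w}$. By Appendix \ref{App},
\begin{equation}\label{gradT}
G_0(\nabla\cT,\nabla\cT)=\frac{E-2-w}{1+w},
\end{equation}
which is negative when $E\le\frac32$ and $w>-\frac12$.

In $I_\pm$ we extend it as $\pm\tau\omega(R)$. Here $\omega=\sqrt{1+R^2}$ for $R\ge2$, $\omega$ is a positive constant for $R\le1$, and $0\le d\log\omega/dR\le R/(1+R^2)$. Where $R\ge1$ we have
$$
|d\log\omega|^2_{g^+}\le\frac{R^2(R^2+E)}{(1+R^2)^2}<1,
$$
so the gradient is timelike throughout $I_\pm$.

In the exterior we take $\cT=\sigma q(t)$, where
$$
q=\chi\sinh t+(1-\chi)\operatorname{sign}(t)\sqrt{R^2-1},
$$
and $\chi$ is a cut-off function equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. On $[-3,3]$ the function $q$ is $C^1$-close to $\sinh t$, so $G_0(\nabla\cT,\nabla\cT)=q^2-q'^2<0$. For $|t|\ge3$ we have $R\ge2$ and $E\le\cosh2z\le\frac32$, so \eqref{gradT} applies.
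\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{S:proof}

For Theorem \ref{main1} we use the function $\cT$ of Lemma \ref{L:time} and put $I=I_+$. For Theorem \ref{main2} we reverse time: we replace $\cT$ and the exterior coordinate $t$ by their negatives, and put $I=I_-$. In both cases $\cH=\partial I$, and $I$ is the cone over a CCE manifold which satisfies \eqref{large}. The rest of the argument is the same for the two theorems.

\subsection{The continuations}

Let $G$ be the metric given by Theorem \ref{main3} on $I\cap\{\tau<\tau_0\}$. On $\overline I$ the functions $\cT$ and $\varrho$ are comparable, and $\tau\le C\varrho$. So $G$ is defined on $I\cap M_T$ when $T$ is small. Let $G_1=G$ in $I$, and $G_1=G_0$ outside $I$. We fix a smooth Riemannian cone metric $e=d\varrho^2+\varrho^2g_Z$ on $M$.

\begin{lemm}\label{L:Ck}
The tensor $\Pi=G_1-G_0$ is of class $C^k$ on $M_T$, and $|\nabla_e^j\Pi|_e\le C\varrho^{a-j}$ for $j\le k$.
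\end{lemm}

\begin{proof}
Over compact subsets of $X$ this follows from \eqref{form}. Near $\cH$, let $x^i$ be local coordinates on $Y$. Since $s=\log r+\frac12\log w$ and $dw/dt=-2w\sqrt F$, we have
$$
r\partial_r=\partial_s,\qquad w\partial_w=\tfrac12\partial_s-\frac1{2\sqrt F}\,\partial_t .
$$
By \eqref{int}, the functions $R'/R$ and $z$ are bounded for large $t$, together with all their $t$-derivatives. So these two vector fields and the fields $w\partial_{x^i}$ are bounded with respect to $ds^2+g^+$, together with all their covariant derivatives.

By \eqref{form}, $\tau^{-2}\Pi=O(\tau^a)$. Therefore, for any $V_i\in\{r\partial_r,\partial_w,\partial_{x^1},\dots,\partial_{x^4}\}$,
$$
\big|V_1\cdots V_j\big(\Pi(V_{j+1},V_{j+2})\big)\big|\le C\tau^{a+2}w^{-j-2}=Cr^{a+2}w^{\frac a2-1-j}.
$$
By \eqref{large}, the exponent of $w$ is positive for $j\le k$. So the extension by zero is of class $C^k$, and the stated bounds hold.
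\end{proof}

Thus $G_1$ is a vacuum metric on $M_T$. For $0<c\le1$ we define
$$
G_c=\lambda^{-2}\delta_\lambda^*G_1,\qquad\lambda=c^{1/a}.
$$
This is again a vacuum metric on $M_T$. It equals $G_0$ outside $I$, and in $I$ it has the form \eqref{form} with $c\varphi$ in place of $\varphi$. Lemma \ref{L:Ck} gives property (3). Combined with the regularity of $G_0$ near $\cH_\pm$, it also gives (5) in the first case and $(5')$ in the second.

\subsection{The causal structure}

By Lemma \ref{L:Ck}, $|G_c-G_0|_e\le CT^a$ on $M_T$. Since $Z$ is compact and $G_0$, $e$, $\cT$ are homogeneous, we can decrease $T$ so that $\cT$ is temporal for every $G_c$, and so that
\begin{equation}\label{speed}
|V|_e\le C\,|d\cT(V)|\qquad\text{for every $G_c$-causal vector }V.
\end{equation}
Consider a past-inextendible causal curve which starts in $\{\cT>-1\}$ and does not meet $\Sigma$. By \eqref{speed} it has finite $e$-length, so it converges in $M\cup\{O\}$. Its limit must be $O$. This proves (2).

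In the same way, the metric induced on $\Sigma$ is uniformly equivalent to the one induced by $e$. It is complete because $\Sigma$ is closed in $M\cup\{O\}$. The hypersurface $\Sigma$ projects diffeomorphically onto the subset $\{\cT<0\}$ of $Z$. This subset is $\overline X$ with an open collar attached, so $\Sigma\cong\R^3\times\Sp^2$.

In the past interior the $\tau$-lines are timelike geodesics ending at $O$. Along them the Kretschmann scalar is $\tau^{-4}$ times the squared norm of the Weyl tensor of the filling. That tensor is not zero along the totally geodesic sphere $\{0\}\times\Sp^2$, which has positive curvature. So the curvature blows up at $O$.

Next, no past-directed causal curve starting outside $\overline I$ converges to $O$. Indeed, such a curve would have to stay in $\{\cT>0\}$. In the exterior, $t$ decreases along it and $|d\log\sigma|\le|dt|$ by \eqref{extmetric}. So $\sigma$ stays bounded below while $t>0$.

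On the other hand, every point of $I$ is joined to $O$ by a timelike $\tau$-line, and every point of $\cH$ is joined to $O$ by a null generator. On $\cH$ the vector $-\nabla w=\frac2r\partial_r$ is null and future-directed. So a past-directed timelike curve starting on $\cH$ leaves $\overline I$ at once. Hence $I$ is the chronological future of $O$ for every $G_c$, and the future domain of dependence of $\Sigma$ is as stated. This proves (1).

\subsection{The continuations are distinct}

Suppose that $G_c$ and $G_{c'}$ are isometric near $O$. A past-directed timelike curve in $I$ which starts at $p$ stays in $\{\varrho\le C\cT(p)\}$. So near $O$ the isometry preserves the set $I$ and the function $d$ of Section \ref{S:unstable}. By Lemma \ref{L:inv}, radial geodesics converge to $O$. The isometry therefore maps germs of radial geodesics bijectively to germs of radial geodesics. The formula in Lemma \ref{L:inv} now gives $c=c'$. This proves (4), and completes the proof of Theorems \ref{main1} and \ref{main2}. \qed

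\appendix

\section{The coordinates $(r,w)$}\label{App}

In the interior $\tau^2=wr^2$, and in the exterior $\sigma^2=-wr^2$. In both regions $w'=-2wR'/R$, so $dt^2=dw^2/(4w^2F)$. Hence both $-d\tau^2+\tau^2dt^2$ and $d\sigma^2-\sigma^2dt^2$ are equal to
$$
-w\,dr^2-r\,dr\,dw+\frac{r^2}{4w}\Big(\frac1F-1\Big)dw^2 .
$$
The last equations of \eqref{int} and \eqref{ext} both read $F=1+wE$. This gives \eqref{rw}. Since $z'^2=4w^2Fz_w^2$, both definitions of $E$ become $E=\cosh2z+\frac43wFz_w^2$. This gives \eqref{EF}.

In both regions the other two equations read
$$
z''+4\frac{R'}Rz'=-3w\sinh2z,\qquad\Big(\frac{R'}R\Big)'=1-F-z'^2=-w\big(E+4wFz_w^2\big).
$$
Differentiating $z'=-2(R'/R)\,wz_w$, we find
$$
z''+4\frac{R'}Rz'=4Fw\,(wz_{ww}-z_w)+2w^2z_w\big(E+4wFz_w^2\big),
$$
which yields \eqref{ode}.

Finally, the inverse of the $(r,w)$ block of \eqref{rw} is given by
$$
G_0^{rr}=E,\qquad G_0^{rw}=-\frac{2F}r,\qquad G_0^{ww}=\frac{4wF}{r^2}.
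$$
For $\cT=\pm r\sqrt{1+w}$ we obtain
$$
G_0(\nabla\cT,\nabla\cT)=E(1+w)-2F+\frac{wF}{1+w}=\frac{E-2-w}{1+w},
$$
which is \eqref{gradT}.

\end{document}
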